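# Note on the local laws of the number of prime factors of almost all polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula of Sathe–Selberg type for the number of $n\leqslant x$ such that $Q_j(n)$ has exactly $k_j$ distinct prime factors $(1\leqslant j\leqslant r)$. It holds for almost all tuples of integer polynomials of given degrees, of height at most $H$ and without fixed divisor, uniformly for $k_j\ll\log\log H$ and $(\log H)^B\leqslant x\leqslant H/(\log H)^B$. The Bateman–Horn and polynomial Chowla estimates for almost all polynomials are obtained in the same range.

Let $\omega(m)$ count the distinct primes dividing $m$, and let $\log_k$ be the $k$-fold iterated logarithm. By the theorem of Sathe and Selberg [5], for fixed $R$ and $1\leqslant k\leqslant R\log_2x$, the number of $m\leqslant x$ with $\omega(m)=k$ is asymptotic to

$$\frac{x(\log_2x)^{k-1}}{(k-1)!\,\log x}\cdot\frac1{\Gamma(\kappa+1)}\prod_p\Big(1+\frac{\kappa}{p-1}\Big)\Big(1-\frac1p\Big)^{\kappa}\qquad\Big(\kappa:=\frac{k-1}{\log_2x}\Big).\tag{1}$$

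No analogue of (1) is known for the values of any given irreducible polynomial of degree at least 2. Tenenbaum [9] proved upper bounds of the expected order, jointly for several polynomials, once $x$ exceeds a constant multiple of the height of their product.

Asymptotic formulae become accessible if one allows a small exceptional set among the polynomials of height at most $H$. For prime values, Skorobogatov and Sofos [6] treated $x$ up to a power of $\log H$. Browning, Sofos and Teräväinen [1] reached $x=H^c$, with $c$ of order the reciprocal of the degree. Recently Sofos [7] dealt with $k=2$ and $k=3$, with logarithmic weights and $x$ up to a power of $\log H$. He also showed that the identities behind his proof have no counterpart for $k=4$.

We obtain the unweighted formula for every $k$ in the range of (1), for any number of polynomials, and for $x$ almost as large as $H$, whatever the degrees.

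Let $\mathcal P_d$ be the set of polynomials of degree $d$ in $\mathbb Z[X]$ with positive leading coefficient and all coefficients at most $H$ in modulus. Fix $r,d_1,\dots,d_r\geqslant1$ and put $\mathcal P:=\mathcal P_{d_1}\times\dots\times\mathcal P_{d_r}$. A tuple $\mathbf Q=(Q_1,\dots,Q_r)\in\mathcal P$ is *admissible* if $Q_1\cdots Q_r$ has no fixed prime divisor. A positive proportion of tuples are admissible [6]. Arithmetic functions are set equal to $0$ at integers $m\leqslant0$, and the condition $\omega(m)=k$ is understood to include $m\geqslant1$. We write

$$L:=\log H,\qquad \ell_j:=\log(Hx^{d_j}),\qquad \xi_j:=\log\ell_j,\qquad \kappa_j:=(k_j-1)/\xi_j,$$

$$\pi_{\mathbf k}(x;\mathbf Q):=\#\{n\leqslant x:\ \omega(Q_j(n))=k_j\ (1\leqslant j\leqslant r)\}.$$

Given $B$, put $w:=L^B$ and define the singular series, truncated as in [1], [6], [7], by

$$\lambda_{\mathbf Q}(\mathbf z):=\prod_{j\leqslant r}\frac1{\Gamma(z_j+1)}\prod_{p\leqslant w}\bigg\{\Big(1-\frac1p\Big)^{z_1+\dots+z_r-r}\ \frac1p\sum_{0\leqslant h<p}\ \prod_{j:\,p\mid Q_j(h)}z_j\bigg\}.\tag{2}$$

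**Theorem 1.** *Let $A,R\geqslant1$, and let $B$ be sufficiently large in terms of $A,R,r,d_1,\dots,d_r$. All admissible tuples $\mathbf Q\in\mathcal P$, with $O(|\mathcal P|/L^A)$ exceptions, satisfy*

$$\pi_{\mathbf k}(x;\mathbf Q)=\Big\{1+O\Big(\frac{(\log_3H)^c}{\log_2H}\Big)\Big\}\lambda_{\mathbf Q}(\boldsymbol\kappa)\,x\prod_{j\leqslant r}\frac{\xi_j^{\,k_j-1}}{(k_j-1)!\,\ell_j}\tag{3}$$

*and $\lambda_{\mathbf Q}(\boldsymbol\kappa)\gg(\log_3H)^{-c}$, simultaneously for all $w\leqslant x\leqslant H/w$ and $1\leqslant k_j\leqslant R\log_2H$. The exponent $c$ depends only on $R,r$ and the degrees.*

The proof has the following by-product.

**Theorem 2.** *In the same range of $x$, and with the same bound for the number of exceptional admissible tuples,*

$$\sum_{n\leqslant x}\prod_{j\leqslant r}\Lambda(Q_j(n))=\lambda_{\mathbf Q}(\mathbf 0)\,x+O\Big(\frac x{L^A}\Big),\qquad \sum_{n\leqslant x}\prod_{j\leqslant r}\mu(Q_j(n))\ll\frac x{L^A}.\tag{4}$$

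*Remarks.* (i) For every fixed $k$, almost all admissible polynomials $Q$ thus satisfy $\omega(Q(n))=k$ for $H^{1-o(1)}$ integers $n\leqslant H$. This includes the cases $k\geqslant4$ not reached in [7].

(ii) The size $H$ is a natural limit for $x$. When $n$ is much larger than $H$, the values $Q(n)$ $(Q\in\mathcal P_d)$ form a sparse subset of their range.

(iii) Our exponent $B$ is large, whereas [6] and [7] allow $x$ close to $(\log H)^r$. Unlike [1], we let all the coefficients vary. The implied constants are ineffective, because Siegel's theorem is used.

(iv) As in [1], we combine a general transfer principle with an approximation of the function under study. The transfer principle below is the source of the long range. The approximation rests on the splitting of an integer into a friable and a sifted part, with Rankin's method controlling the former. This goes back to Erdős [2] and is applied to local laws in [9]. An approximation of the same shape is used for divisor functions by Walsh [10].

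Write $\mathrm e(u):=\mathrm e^{2\pi iu}$. Let $\mathcal B$ be the set of integer polynomials of degree at most $d$ with coefficients at most $3H$ in modulus. The equation $Q(n)=m$ determines the coefficients of degrees $0,1,\dots,d-1$ successively modulo $n$, and then the last one. Hence

$$\#\{Q\in\mathcal B:\ Q(n)=m\}\ll(H/n)^d\qquad(1\leqslant n\leqslant H,\ m\in\mathbb Z).\tag{5}$$

**Proposition.** *For each $d\geqslant1$ there is a constant $C$ with the following property. Let $K\geqslant2$, $K^C\leqslant x\leqslant H/K^C$ and $Y:=Hx^d$. Let $E:\mathbb Z\to\mathbb C$ be supported in $[1,2^{d+1}Y]$, with $\sum_m|E(m)|^2\leqslant Y$ and*

$$\bigg|\sum_{\substack{m\leqslant y\\ m\equiv h\ (\mathrm{mod}\ q)}}E(m)m^{it}\bigg|\leqslant\frac Y{K^C}\qquad(y\geqslant1,\ h\in\mathbb Z,\ q\leqslant K^C,\ |t|\leqslant xK^C).\tag{6}$$

*If $\sum_{x<n\leqslant2x}|\alpha_n|^2\leqslant x$, then*

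$$\frac1{|\mathcal P_d|}\sum_{Q\in\mathcal P_d}\bigg|\sum_{x<n\leqslant2x}\alpha_nE(Q(n))\bigg|\ll_d\frac xK.\tag{7}$$

*Proof.* The variables $n,n'$ run over $]x,2x]$. The constants $c_1,c_2,c_3$ depend only on $d$, and $C$ is chosen last. For $G\in\ell^2(\mathbb Z)$ put

$$\|G\|^2:=\frac1Y\sum_m|G(m)|^2,\qquad \widehat G(\theta):=\sum_mG(m)\mathrm e(-m\theta),\qquad S(G,Q):=\frac1x\sum_n\alpha_nG(Q(n)).$$

By (5) and the Cauchy–Schwarz inequality,

$$\sum_{Q\in\mathcal B}|G(Q(n))|^2\ll H^{d+1}\|G\|^2,\qquad\sum_{Q\in\mathcal B}|S(G,Q)|^2\ll H^{d+1}\|G\|^2.\tag{8}$$

We may therefore assume that $K$ is large. We may also restrict (7) to the set $\mathcal P^*$ of polynomials whose leading coefficient exceeds $H/K^2$.

Put $U:=\lfloor H/(xK^2)\rfloor$ and

$$\mathfrak m(\theta):=\frac1{x^2}\sum_{n,n'}\bigg|\frac1U\sum_{u\leqslant U}\mathrm e\big(\theta u(n'-n)n'^{\,d-1}\big)\bigg|^2.$$

We claim that, for a suitable $F=K^{c_3}$ with $c_3\geqslant2$, the inequality $\mathfrak m(\theta)>K^{-4}$ forces $\theta$ to lie within $\Delta:=Fx/Y$ of a fraction with denominator at most $F$.

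Indeed, expanding the square shows that there are $\gg U/K^4$ integers $v\in[1,U]$ for which

$$\Big|\sum_{n'}\mathrm e\big(\theta v(n'-n)n'^{\,d-1}\big)\Big|\gg x/K^4$$

holds for some $n$. The phase has degree $d$ in $n'$ and leading coefficient $\theta v$. Let $\langle\cdot\rangle$ denote the distance to $\mathbb Z$. Weyl's inequality, in the form of [3, Lemma 4.4], provides for each such $v$ a positive integer $k\leqslant K^{c_1}$ with $\langle kv\theta\rangle\leqslant\varepsilon:=K^{c_1}/x^d$. A single $k$ serves for at least $\eta U$ values of $v$, where $\eta:=K^{-c_2}$. Two of these values differ by some $q_1\leqslant2/\eta$, so that $\beta:=\langle q_1k\theta\rangle\leqslant2\varepsilon$.

Suppose $\beta>0$. As $v\leqslant U$ runs through a class modulo $q_1$, the point $kv\theta$ moves by steps of length $\beta$. It visits the $\varepsilon$-neighbourhood of $\mathbb Z$ at most $\beta U/q_1+2$ times, and each visit comprises at most $4\varepsilon/\beta$ terms. Thus $\eta U\leqslant4\varepsilon U+8q_1\varepsilon/\beta$. Since $\varepsilon\leqslant\eta/8$, we get $\beta\leqslant16q_1\varepsilon/(\eta U)$. As $Ux^d\gg Y/(xK^2)$, the claim follows.

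Fix a Schwartz function $\vartheta$ whose Fourier transform takes values in $[0,1]$, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For each reduced fraction $h/q\in[0,1[$ with $q\leqslant F$, define

$$\Phi_{h/q}(y):=\Delta\sum_mE(m)\mathrm e(-hm/q)\vartheta\big(\Delta(y-m)\big)=\int_{\mathbb R}\widehat E(h/q+\theta)\,\widehat\vartheta(\theta/\Delta)\,\mathrm e(\theta y)\,\mathrm d\theta.$$

Then $\int|\Phi_{h/q}|^2\leqslant Y$ and $\int|\Phi'_{h/q}|^2\ll\Delta^2Y$. Write

$$E(m)=G(m)+\sum_{h/q}\mathrm e(hm/q)\Phi_{h/q}(m).$$

The arcs of radius $2\Delta$ centred at our fractions are disjoint modulo 1. Hence $\|G\|\leqslant1$, and $\widehat G(\theta)=0$ whenever $\mathfrak m(\theta)>K^{-4}$.

We first treat $G$. Let $W(Q)$ be the product, over the $d+1$ coefficients $a_i$ of $Q$, of $\min\{1,(2-|a_i|/H)^+\}$. We expand $\sum_QW(Q)|S(G,Q)|^2$. In the term of index $(n,n')$, we replace $Q$ by $Q+u(X-n)X^{d-1}$ and average over $u\leqslant U$. This substitution leaves $Q(n)$ unchanged. It alters $W(Q)$ by $O(K^{-2})$, and only for $Q\in\mathcal B$. With

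$$G_{n,n'}(m):=\frac1U\sum_{u\leqslant U}G\big(m+u(n'-n)n'^{\,d-1}\big),$$

the first bound in (8) and Parseval's formula give

$$\frac1{H^{d+1}}\sum_QW(Q)|S(G,Q)|^2\ll\frac1{K^2}+\frac1{x^2}\sum_{n,n'}|\alpha_n\alpha_{n'}|\,\|G_{n,n'}\|\ll\frac1{K^2}+\Big(\frac1Y\int_0^1|\widehat G|^2\,\mathfrak m\Big)^{1/2}\ll\frac1{K^2}.$$

So the contribution of $G$ to (7) is acceptable.

Now let $\Phi=\Phi_{h/q}$. Once the class of $Q$ modulo $q$ is fixed, the factor $\mathrm e(hQ(n)/q)$ can be absorbed into $\alpha_n$. There are at most $F^2$ fractions and $F^{d+1}$ classes. It therefore suffices to prove, for every sequence $(\alpha_n)$ as in the statement, that

$$\sum_{Q\in\mathcal P^*}|S(\Phi,Q)|^2\ll H^{d+1}F^{-d-7}.\tag{9}$$

Changing each coefficient of $Q$ by a real number in $[0,1]$ changes $Q(n)$ by at most $v_0:=2^{d+1}x^d$. The function $G_1(m):=\sup_{|v|\leqslant v_0}|\Phi(m+v)-\Phi(m)|$ satisfies

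$$G_1(m)^2\leqslant v_0\int_{m-v_0}^{m+v_0}|\Phi'|^2,\qquad\text{whence}\qquad\|G_1\|\ll v_0\Delta\ll Fx/H.$$

By (8), we may thus bound the sum in (9) by an integral over real polynomials, with an acceptable error. Write these polynomials as $aP$, where $H/K^2\leqslant a\leqslant2H$ and $P$ is monic with coefficients at most $2K^2$ in modulus. The Jacobian is $a^d$ and $K^{2d}\leqslant F^d$. So it is enough to show that, for each such $P$,

$$I:=\int_{H/K^2}^{2H}|S(\Phi,aP)|^2\frac{\mathrm da}a\ll F^{-2d-7}.$$

Since $x\geqslant K^C$, the numbers $\log P(n)$ are spaced $\gg1/x$ apart, and $aP(n)$ lies in $[Y/(2K^2),2^{d+2}Y]$. Choose a smooth function $\varrho$ with values in $[0,1]$, equal to $1$ on this interval, supported in $[Y/(4K^2),2^{d+3}Y]$, and such that $y\varrho'(y)\ll1$. Put

$$\varphi(t):=\int_0^\infty\varrho(y)\Phi(y)y^{-1-it}\,\mathrm dy.$$

Plancherel's formula yields

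$$I\leqslant\frac1{2\pi}\int_{\mathbb R}|\varphi(t)|^2\bigg|\frac1x\sum_n\alpha_nP(n)^{it}\bigg|^2\mathrm dt,\qquad\int_{\mathbb R}t^2|\varphi(t)|^2\,\mathrm dt\ll\Delta^2Y^2+K^2\ll F^2x^2.$$

Let $T:=xF^{2d+5}$. The range $|t|>T$ contributes $\ll F^{-4d-8}$. For $|t|\leqslant T$ we use the mean value theorem for exponential polynomials with $\delta$-spaced frequencies [4, ch. 7], which bounds the mean square integral by $O(T+1/\delta)$ times the sum of the squared moduli of the coefficients. We obtain

$$I\ll F^{-4d-8}+F^{2d+5}\sup_{|t|\leqslant T}|\varphi(t)|^2.\tag{10}$$

Finally, with $s:=v/\Delta$,

$$\varphi(t)=\int_{\mathbb R}\vartheta(v)\sum_mE(m)\mathrm e(-hm/q)m^{-it}\cdot\frac{\varrho(m+s)}{m+s}\Big(1+\frac sm\Big)^{-it}\mathrm dv.$$

The range $|v|>x/8$ trivially contributes $\ll K^2/x$. If $|v|\leqslant x/8$, then $|s|\leqslant Y/(8K^2)$. The factor after the dot is then supported on $m\geqslant Y/(8K^2)$, and its total variation in $m$ is $\ll(K^4+K^6F^{2d+4}|v|)/Y$. Partial summation and (6) give $\varphi(t)\ll F^{2d+8}K^{-C}$ for $|t|\leqslant T$. Inserting this into (10), with $C$ large, completes the proof. □

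*Proof of Theorem 1.* Let $K:=L^{A'}$, where $A'$ is large in terms of $A,R,r$ and the degrees, and assume that $B$ is large in terms of $A'$. Exponents written $O(1)$ will depend only on $R,r$ and the degrees. A quantity is *negligible* if it is $\ll_NL^{-N}$ for every $N$. We denote by $\mathbb E$ the average over $\mathbf Q\in\mathcal P$, and put

$$D:=\mathrm e^{\sqrt L},\qquad V:=\prod_{p\leqslant w}(1-1/p).$$

Let $P^+$ and $P^-$ denote the largest and the smallest prime factor. Each $m\geqslant1$ factors uniquely as $m=ab$ with $P^+(a)\leqslant w<P^-(b)$. We call $a=a(m)$ the friable part and $b=b(m)$ the sifted part. Inserting Rankin's weight $(a/D)^{1/\log w}$, we see that, for fixed $c'\geqslant1$,

$$\sum_{a>D,\ P^+(a)\leqslant w}\frac{c'^{\,\omega(a)}}a\quad\text{is negligible.}\tag{11}$$

We begin by constructing an approximation to $z^{\omega(m)}$ for $|z|\leqslant R$. Define $\tau_z$ and $f_z$ by

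$$\sum_n\frac{\tau_z(n)}{n^s}=\zeta(s)^z,\qquad\sum_u\frac{f_z(u)}{u^s}=\zeta(s)^{-z}\prod_{p>w}\Big(1+\frac z{p^s-1}\Big).$$

Then $f_z*\tau_z$ is the restriction of $z^\omega$ to sifted integers. The Euler product shows that

$$\sum_u\frac{|f_z(u)|}{u^{1-1/\log w}}\ll(\log w)^{O(1)},\qquad\sum_u\frac{f_z(u)}u=V^z\{1+O(1/w)\}.\tag{12}$$

Let $J:=\lceil10B\rceil$. By the Selberg–Delange theorem [8, ch. II.5], there are entire functions $c_i(z)$, with $c_0(z)=1/\Gamma(z)$, such that

$$\sum_{n\leqslant y}\tau_z(n)=y\sum_{0\leqslant i\leqslant J}c_i(z)(\log y)^{z-1-i}+O\big(y(\log y)^{\Re z-J-2}\big)\qquad(y\geqslant2).$$

Let $\psi_z(y)$ be the derivative of the main term. We set $\delta_z(y):=0$ for $y<\sqrt H$, and

$$\delta_z(y):=\frac1V\sum_{u\leqslant D}\frac{f_z(u)}u\,\psi_z\Big(\frac yu\Big)\quad(y\geqslant\sqrt H),\qquad M_z(m):=z^{\omega(a(m))}\delta_z(b(m)).$$

These are entire functions of $z$. For $\sqrt H\leqslant y\leqslant H^{O(1)}$, it follows from (12) that

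$$\delta_z(y)=(\log y)^{z-1}\Big\{\frac{V^{z-1}}{\Gamma(z)}+O\Big(\frac{(\log w)^{O(1)}}L\Big)\Big\},\qquad y\delta_z'(y)\ll L^{\Re z-2}(\log w)^{O(1)}.\tag{13}$$

In particular $M_z(m)\ll(\log w)^{O(1)}$ when $|z|=1$ and $m\leqslant H^{O(1)}$.

Let $|z|=1$, let $d$ be one of the $d_j$, and let $Y=Hx^d$ with $1\leqslant x\leqslant H$. We shall show that

$$\sum_{\substack{m\leqslant y\\ m\equiv h\ (\mathrm{mod}\ q)}}\big\{z^{\omega(m)}-M_z(m)\big\}m^{it}\ll\frac Y{w^2}\qquad(y\leqslant2^{d+1}Y,\ q\leqslant w,\ |t|\leqslant Y^{2/3}).\tag{14}$$

By (11), we may discard the integers with $a(m)>D$. Fix $a\leqslant D$ and put $Y':=2^{d+1}Y/a$. Sifted integers are coprime to $q$, so the congruence can be detected by at most $w$ characters $\chi$ modulo $q$. Since $\sum1/a\ll\log w$, it suffices to prove that

$$\sum_{b\leqslant y,\ P^-(b)>w}\big\{z^{\omega(b)}-\delta_z(b)\big\}\chi(b)b^{it}\ll\frac{Y'}{w^4}\qquad(y\leqslant Y').\tag{15}$$

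Let $\epsilon_\chi$ equal $1$ if $\chi$ is principal and $0$ otherwise. In the terms involving $\delta_z$, we detect the condition $P^-(b)>w$ by Möbius inversion, and use (11) to retain only the divisors up to $D$. We then compare each sum over a progression with an integral. The total variation of $\delta_z(v)v^{it}$ is $\ll L^2(1+|t|)$, and $DqL^2Y^{2/3}/Y'$ is negligible. Therefore

$$\sum_{b\leqslant y,\ P^-(b)>w}\delta_z(b)\chi(b)b^{it}=\epsilon_\chi V\int_0^y\delta_z(v)v^{it}\,\mathrm dv+O(Y'/w^4).\tag{16}$$

Suppose first that $\chi$ is principal and $|t|\leqslant w^5$. We sum the convolution $f_z*\tau_z$, using $|\tau_z|\leqslant1$ and (12) to remove the terms with $u>D$. This gives

$$\sum_{b\leqslant y,\ P^-(b)>w}z^{\omega(b)}=V\int_0^y\delta_z(v)\,\mathrm dv+O(Y'L^{-J})\qquad(y\leqslant Y').$$

Partial summation costs a factor $O(w^5L)$, and (15) follows from (16).

In the remaining cases, the right side of (16) is $\ll Y'/w^4$, by (13) and an integration by parts. For the terms $z^{\omega(b)}$ we use the classical consequence of the Vinogradov–Korobov zero-free region [4, ch. 9] and of Siegel's theorem: for every $N$,

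$$\sum_{n\leqslant v}\Lambda(n)\chi(n)n^{it}=\epsilon_\chi\frac{v^{1+it}}{1+it}+O_N\Big(\frac v{L^N}\Big)\qquad\big(\mathrm e^{L^{3/4}}\leqslant v\leqslant H^{O(1)},\ q\leqslant w,\ |t|\leqslant H^{O(1)}\big).\tag{17}$$

Apart from a negligible proportion, the integers $b\leqslant Y'$ have the form $b=b'p$ with $p>\max\{\mathrm e^{L^{3/4}},P^+(b')\}$. For fixed $b'$, the prime $p$ runs over an interval. By (17), the sum of $\chi(p)p^{it}$ over this interval is $\ll Y'/(b'w^5)$. Summing over $b'$ proves (15), and hence (14).

Now put

$$M^{(k)}(m):=\frac1{2\pi i}\oint_{|z|=1}M_z(m)\frac{\mathrm dz}{z^{k+1}},\qquad E_k(m):=\mathbf 1_{\omega(m)=k}-M^{(k)}(m).$$

Let $w\leqslant x\leqslant H/w$. The difference between $\prod_j\mathbf 1_{\omega(Q_j(n))=k_j}$ and $\prod_jM^{(k_j)}(Q_j(n))$ is a sum of $r$ terms $\alpha_nE_{k_j}(Q_j(n))$, where $\alpha_n\ll L^{r-1}$ does not depend on $Q_j$. We bound the contribution of $n\leqslant x/K$ trivially, and split the remaining range dyadically. On each piece, (14) shows that the Proposition applies to $E_{k_j}/L$, restricted to the appropriate interval. Thus

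$$\mathbb E\,\bigg|\pi_{\mathbf k}(x;\mathbf Q)-\sum_{n\leqslant x}\prod_{j\leqslant r}M^{(k_j)}(Q_j(n))\bigg|\ll\frac{xL^r}K.\tag{18}$$

We next evaluate $\sum_{n\leqslant x}\prod_jM_{z_j}(Q_j(n))$ for $|z_j|\leqslant R$. For squarefree friable $s$, put

$$\gamma_s(n):=\prod_{p\mid s}\Big(\prod_{j:\,p\mid Q_j(n)}z_j-1\Big),\qquad Z(n):=\sum_{s\leqslant D^r}\gamma_s(n).$$

Let $Z^*$ be the mean value of the periodic function $Z$. If $\mathbf Q$ is admissible, then $Q_1\cdots Q_r$ has at most $\sum d_j$ roots modulo each prime. By (11), $Z^*$ then differs negligibly from the product over $p\leqslant w$ of the averages over $h$ in (2). In particular $Z^*\ll(\log w)^{O(1)}$. We claim that

$$\mathbb E\,\bigg|\sum_{n\leqslant x}\{Z(n)-Z^*\}\bigg|^2\ll x(\log w)^{O(1)}+x^2D^{O(1)}/H.\tag{19}$$

The law of $\mathbf Q$ modulo an integer $q$ is within $O(q/H)$ of the uniform law in total variation. After expanding the square, we may therefore use the uniform law, at the cost of the last term in (19). Distinct primes are then independent, and so are the vectors $\mathbf Q(n)$ and $\mathbf Q(n')$ modulo $p$ when $p\nmid n-n'$. The mean $\nu_p$ and the variance $\sigma_p$ of $\gamma_p(n)$ do not depend on $n$, and both are $\ll1/p$. Extending them multiplicatively, we find that $\gamma_s(n)\overline{\gamma_{s'}(n')}$ has expectation

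$$\sum_{u\mid(s,s')}\sigma_u\,\nu_{s/u}\,\overline{\nu_{s'/u}}\ \mathbf 1_{u\mid n-n'}.$$

Subtracting from $\gamma_s$ and $\gamma_{s'}$ their means over a period replaces $\mathbf 1_{u\mid n-n'}$ by $\mathbf 1_{u\mid n-n'}-1/u$. The sum of the latter over $n,n'\leqslant x$ is $O(x)$. Summation over $u$, $s/u$ and $s'/u$ gives (19).

Call a pair $(\mathbf Q,n)$ with $n\leqslant x$ *regular* if $n>x/K$, all leading coefficients exceed $H/K$, and $a(Q_j(n))\leqslant D$ for all $j$. The first two conditions ensure that $Q_j(n)>0$. By (5) and (11), the proportion of irregular pairs is $\ll1/K$.

By (5) again, $\prod_jM_{z_j}(Q_j(n))$ and $Z(n)$ have mean square $\ll L^{O(1)}$ over all pairs. Indeed, both are at most $L^{O(1)}\prod_jc'^{\,\omega(|Q_j(n)|)}$ for a constant $c'$, unless some $Q_j(n)$ vanishes. That case has probability $O(1/H)$, and then $Z(n)\ll D^{O(1)}$. Hence irregular pairs contribute $\ll xL^{O(1)}/\sqrt K$ on average to the sums over $n$ of these two functions.

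For a regular pair, we have $\prod_jz_j^{\omega(a(Q_j(n)))}=Z(n)$ and $\log b(Q_j(n))=\ell_j+O(\sqrt L)$. So (13) gives

$$M_{z_j}(Q_j(n))=z_j^{\omega(a(Q_j(n)))}\,\ell_j^{\,z_j-1}\Big\{\frac{V^{z_j-1}}{\Gamma(z_j)}+O(L^{-2/5})\Big\}.$$

We apply (19) at $\mathbf z$ for the main term, and at $(R,\dots,R)$ for the error term. For admissible $\mathbf Q$, we obtain

$$\sum_{n\leqslant x}\prod_{j\leqslant r}M_{z_j}(Q_j(n))=x\big\{z_1\cdots z_r\,\lambda_{\mathbf Q}(\mathbf z)+O(L^{-1/3})\big\}\prod_{j\leqslant r}\ell_j^{\,z_j-1}+O\big(\mathcal E(\mathbf z,\mathbf Q)\big),\tag{20}$$

where $\mathcal E\geqslant0$ and $\mathbb E\,\mathcal E\ll xL^{O(1)}/\sqrt K$, uniformly in $\mathbf z$.

Write

$$\Pi:=x\prod_{j\leqslant r}\frac{\xi_j^{\,k_j-1}}{(k_j-1)!\,\ell_j},$$

so that $\Pi\gg xL^{-O(1)}$. In the definition of $M^{(k_j)}$, we move the contour to $|z_j|=k_j/\xi_j\leqslant R$ and insert (20). By Stirling's formula, the term $O(L^{-1/3})$ contributes $\ll\Pi L^{-1/4}$. Since $(\xi_j/k_j)^{k_j}\leqslant\ell_j$, the term $\mathcal E$ contributes $\ll\Pi L^{O(1)}/\sqrt K$ on average.

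Let $x$ run through a grid of $O(L^2)$ points of $[w,H/w]$, containing both endpoints, with consecutive ratios at most $1+1/L$. There are $O(L)$ choices for $\mathbf k$. If $A'$ is large enough, (18) and Markov's inequality show that all but $O(|\mathcal P|/L^A)$ admissible tuples satisfy, for all these $x$ and $\mathbf k$,

$$\pi_{\mathbf k}(x;\mathbf Q)=\frac x{\ell_1\cdots\ell_r}\big[z_1^{k_1-1}\cdots z_r^{k_r-1}\big]\Big\{\lambda_{\mathbf Q}(\mathbf z)\,\mathrm e^{\xi_1z_1+\dots+\xi_rz_r}\Big\}+O(\Pi L^{-1/4}),\tag{21}$$

where the square brackets denote a Taylor coefficient.

We extract this coefficient by Selberg's method. Suppose that $g$ is holomorphic with $|g|\leqslant1$ on $|z|\leqslant R+1$, and let $\kappa=n/\xi\leqslant R$. Then

$$[z^n]\,g(z)\mathrm e^{\xi z}=\frac{\xi^n}{n!}\{g(\kappa)+O(1/\xi)\}.$$

This is clear for $n=0$. Otherwise, integrate on $|z|=\kappa$ and write $g(z)=g(\kappa)+g'(\kappa)(z-\kappa)+O(|z-\kappa|^2)$. The linear term contributes $0$, and the remainder contributes $\ll\kappa^{2-n}\mathrm e^nn^{-3/2}\ll\xi^{n-1}/n!$. Applying this to each variable in turn, we deduce from (21) that

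$$\pi_{\mathbf k}(x;\mathbf Q)=\Pi\Big\{\lambda_{\mathbf Q}(\boldsymbol\kappa)+O\Big(\frac{\lambda^*_{\mathbf Q}}{\log_2H}+L^{-1/4}\Big)\Big\},\qquad\lambda_{\mathbf Q}^*:=\max_{|z_j|\leqslant R+1}|\lambda_{\mathbf Q}(\mathbf z)|.\tag{22}$$

It remains to show that, with $O(|\mathcal P|/L^A)$ further exceptions,

$$\lambda^*_{\mathbf Q}\ll(\log_3H)^{O(1)},\qquad\lambda_{\mathbf Q}(\mathbf z)\gg(\log_3H)^{-O(1)}\quad(\mathbf z\in[0,R]^r).\tag{23}$$

For admissible $\mathbf Q$, the factor of index $p$ in (2) is $1+O(1/p)$, and it is $\gg1$ on $[0,R]^r$. The primes $p\leqslant y_0:=(\log_2H)^2$ are therefore compatible with (23).

For $\varnothing\neq I\subset\{1,\dots,r\}$, let $\varrho_I(p)$ be the number of common roots modulo $p$ of the $Q_j$ $(j\in I)$. When $p>y_0$, the logarithm of the factor of index $p$ is

$$\frac1p\sum_I\big\{\varrho_I(p)-\mathbf 1_{|I|=1}\big\}\prod_{j\in I}(z_j-1)+O\Big(\frac1{p^2}\Big).$$

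For admissible tuples, $\varrho_I(p)$ coincides with $\varrho_I^*(p):=\min\{\varrho_I(p),\max_jd_j\}$. Under the uniform law modulo $p$, the mean of $\varrho_I^*(p)$ is $\varpi_I(p)=\mathbf 1_{|I|=1}+O(1/p)$. It thus suffices to bound

$$S_I:=\sum_{y_0<p\leqslant w}\frac{\varrho_I^*(p)-\varpi_I(p)}p.$$

Take $N:=\lfloor\log_2H\rfloor$. Each term in the expansion of $S_I^{2N}$ depends on $\mathbf Q$ modulo an integer at most $w^{2N}=H^{o(1)}$. Up to an error $H^{-1+o(1)}$, we may therefore treat the summands of $S_I$ as independent centred variables of size $O(1/p)$. The standard moment bound for such sums gives

$$\mathbb E\,S_I^{2N}\leqslant\{O(N/y_0)\}^N+H^{-1+o(1)}\ll L^{-A}.$$

So $|S_I|\leqslant1$ for all $I$, outside an acceptable set. This proves (23).

Now (22) and (23) give (3) on the grid. Between consecutive grid points, the main term varies by a factor $1+O(1/L)$, while $\pi_{\mathbf k}(x;\mathbf Q)$ is non-decreasing. Hence (3) holds throughout the range. □

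*Proof of Theorem 2.* The bound (14) remains true if $z^{\omega(m)}-M_z(m)$ is replaced by $\Lambda(m)-V^{-1}\mathbf 1_{a(m)=1}$. Indeed, this follows from (17) and from (16) with $\delta_z$ replaced by $1/V$.

It is also true for $\mu(m)$. When $\chi$ is non-principal or $|t|>w^5$, the extraction of the largest prime factor applies unchanged. In the other case we use the prime number theorem and (11), since the restriction of $\mu$ to sifted integers is the convolution of $\mu$ with the indicator of friable integers.

The argument giving (18) therefore applies to both sums in (4), with errors $\ll xL^{O(1)}/K$ on average. For the second sum the approximation is $0$. For the first it is

$$V^{-r}\sum_{n\leqslant x}\prod_{j\leqslant r}\mathbf 1_{a(Q_j(n))=1},$$

and on regular pairs the summand equals $Z(n)$, taken at $\mathbf z=\mathbf 0$. By (19), this approximation differs from $\lambda_{\mathbf Q}(\mathbf 0)x$ by an error whose average over admissible tuples is $\ll xL^{O(1)}/\sqrt K$. We conclude by Markov's inequality on a grid of ratio $1+L^{-A-r-1}$, bounding the summands by $O(L^r)$ between grid points. □
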